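\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Blow-up for Kawahara-Type Equations]
{Blow-up for the Generalized Kawahara and Kawahara--Zakharov--Kuznetsov Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Formation of singularities is established for the generalized Kawahara and Kawahara--Zakharov--Kuznetsov equations. For the $L_2$-critical Kawahara equation, with nonlinearity $u^8u_x$, we construct smooth rapidly decreasing solutions on the half-line and on the line which blow up in finite time. Their mass is arbitrarily close to the threshold, and their $H^2$-norm grows like $(T-t)^{-2/3}$. This gives finite time blow-up on a half-strip with Neumann or periodic lateral conditions. For Dirichlet or mixed lateral conditions and every power $p\ge4$, all solutions of negative energy blow up in finite or infinite time. In a channel periodic in the direction of propagation, for $p>4$ and data of zero mean, the blow-up time is finite. The last result also holds for the generalized Zakharov--Kuznetsov equation.
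\end{abstract}

\maketitle

\section{Introduction. Description of main results}\label{S1}

Long waves in media where third and fifth order dispersion compete are described by the Kawahara equation \cite{Kaw}. For a general nonlinearity it reads
\begin{equation}\label{1.1}
u_t-u_{xxxxx}+u_{xxx}+bu_x+g'(u)u_x=0,\qquad b\in\R .
\end{equation}
Adding the transverse term of the Zakharov--Kuznetsov equation (ZK) \cite{ZK} leads to the generalized Kawahara--Zakharov--Kuznetsov equation (KZK)
\begin{equation}\label{1.2}
u_t-u_{xxxxx}+u_{xxx}+u_{xyy}+bu_x+g'(u)u_x=0 .
\end{equation}

Global solutions of \eqref{1.1} on a half-line were constructed by Faminskii and Martynov \cite{FM}. Equation \eqref{1.2} on a half-strip was studied by Larkin \cite{L14} for quadratic $g$. Faminskii \cite{F22} proved global existence for arbitrary data when $|g'(u)|\le c|u|^p$ with $p<8/3$. The conservation laws control the energy norm exactly when $p$ is below the $L_2$-critical value, which is $8$ for \eqref{1.1} and $8/3$ for \eqref{1.2}. This leaves open whether solutions can really break down for stronger nonlinearities.

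For third order equations the answer is known at and near the critical power. Blow-up for the critical generalized KdV equation was discovered by Merle \cite{M01} and Martel and Merle \cite{MM}, and described in \cite{MMR,CM,MP26}. Slightly supercritical powers are treated in \cite{Koch,Lan}, the modified Benjamin--Ono equation in \cite{MP17}, and the cubic ZK equation in \cite{FHRY,BGMY,LY}. These works concern solutions near positive, nondegenerate ground states. Non-existence results of another kind, obtained by the test function method, can be found in \cite{KSY}. For \eqref{1.1} the ground state changes sign, and the linear part has no scaling invariance. We are not aware of an earlier proof of blow-up for \eqref{1.1} or \eqref{1.2}, either for the Cauchy problem or for the problems below.

Let $\Sigma_+=\R_+\times(0,L)$. Following \cite{F22}, we consider \eqref{1.2} in $(0,T)\times\Sigma_+$ with
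\begin{equation}\label{1.3}
u\big|_{t=0}=u_0,\qquad u\big|_{x=0}=u_x\big|_{x=0}=0,
\end{equation}
and one of the lateral conditions
\begin{equation}\label{1.4}
\begin{aligned}
&a)\ u|_{y=0}=u|_{y=L}=0, &\qquad &b)\ u_y|_{y=0}=u_y|_{y=L}=0,\\
&c)\ u|_{y=0}=u_y|_{y=L}=0, &&d)\ u\text{ is $L$-periodic in }y .
\end{aligned}
\end{equation}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L_2$ over the domain under consideration, and $\cS$ for the Schwartz class. The space $\widetilde H^k_+$ consists of the functions with $\partial_x^i\partial_y^j\varphi\in L_2(\Sigma_+)$ for $i+2j\le2k$ which satisfy those conditions \eqref{1.4} that make sense at this regularity. Note that $\widetilde H^1_+\subset L_\infty$. Weak solutions are defined as in \cite[Definition 1.1]{F22}. For a positive increasing weight $\psi(x)$, a strong solution is a weak solution such that
$$
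\psi^{1/2}u\in C_w([0,T];\widetilde H^1_+),\qquad (\psi')^{1/2}u\in L_2(0,T;\widetilde H^2_+).
$$
With $g^*(u)=\int_0^ug$, the energy is
$$
E(u)=\iint\Bigl(\tfrac12\bigl(u_{xx}^2+u_x^2+u_y^2-bu^2\bigr)-g^*(u)\Bigr)dxdy ,
$$
and similarly in one dimension.

Fix a minimizer $Q$ of $(\|f''\|^2+\|f\|^2)/\|f\|^2_{L_{10}}$ on $H^2(\R)$ which is real and even, has $\widehat Q\ge0$, and is normalized by
\begin{equation}\label{1.5}
Q''''+Q=Q^9
\end{equation}
(see Section \ref{S2}). Put $\beta_1=8\|Q'\|^2\big/\bigl(\int Q\bigr)^2$.

\begin{theorem}[finite time blow-up]\label{T1}
Let $g(u)=u^9$, $b\in\R$ and $\delta>0$. There exist $T\in(0,\delta)$ and a solution $u\in C^\infty([0,T);\cS(\overline\R_+))$ of \eqref{1.1} with $u|_{x=0}=u_x|_{x=0}=0$ and $\|u(0)\|<\|Q\|+\delta$, such that
$$
u(t,x)=\lambda^{-1/2}(t)\,Q\Bigl(\frac{x-X(t)}{\lambda(t)}\Bigr)+v(t,x).
$$
As $t\to T$, the remainder $v(t)$ is bounded in $H^2(\R_+)$ and converges in $L_2(\R_+)$, and
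$$
\lambda(t)\sim\bigl(3\beta_1(T-t)\bigr)^{1/3},\qquad X(t)\sim\frac1{\beta_1\lambda(t)},\qquad
\|u_{xx}(t)\|\sim\frac{\|Q''\|}{(3\beta_1(T-t))^{2/3}} .
$$
In the cases b) and d), for every $L>0$ and $T'<T$, the function $u$ is the only weak solution of \eqref{1.2}--\eqref{1.4} in $L_\infty(0,T';\widetilde H^1_+)$ with the initial value $u(0)$. In particular, this problem has no strong solution on $[0,T]$, whatever the weight.
\end{theorem}

\begin{remark}\label{R1}
The same statement holds for the Cauchy problem for \eqref{1.1} on $\R$ (see Remark \ref{R4}). Both the power and the mass are optimal for \eqref{1.1}. Indeed, the mass and the energy of a smooth decaying solution do not increase, so for $p<8$ the $H^2$-norm stays bounded. If $g=u^9$ and $\|u(0)\|\le\|Q\|$, then \eqref{2.1} gives $2E(u)\ge\|u_x\|^2-b\|u\|^2$. This bounds $\|u\|_{H^1}$, hence $\int u^{10}dx$, hence $\|u\|_{H^2}$.
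\end{remark}

In the remaining two cases of \eqref{1.4} a transverse mechanism applies to a large open set of data and to all powers $p\ge4$. In the next two theorems $g(u)=|u|^pu$, or $g(u)=u^{p+1}$ if $p$ is an integer.

\begin{theorem}[negative energy solutions on the half-strip]\label{T2}
Let $p\ge4$ and $\psi=e^{2\alpha x}$, $\alpha>0$, and consider the case a) or c). Suppose that $\psi^{1/2}u_0\in\widetilde H^1_+$, $u_0|_{x=0}=u_{0x}|_{x=0}=0$ and
$$
d\equiv-2E(u_0)-\max(b,0)\|u_0\|^2>0 .
$$
If problem \eqref{1.2}--\eqref{1.4} has a strong solution on $[0,T]$, $T\ge1$, then
$$
\sup_{0\le t\le T}\bigl(1+\|u(t)\|_{\widetilde H^1_+}\bigr)^n\ge c\,d\,T^{1/4},
$$
where $n=n(p)$ and $c=c(p,b,L)>0$. Thus the solution either ceases to exist in finite time or is unbounded in the energy space.
\end{theorem}

\begin{remark}\label{R2}
Let $\varphi\in C_0^\infty(\R^2)$ satisfy $\|\varphi_{xx}\|^2+\|\varphi_y\|^2<2\iint g^*(\varphi)$. The data $h^{-4/p}\varphi((x-1)/h,(y-L/2)/h^2)$ have $d>0$ for small $h$, and their $L_2$-norm tends to zero as $h\to0$. So the decay of $L_2$-small solutions, proved in \cite[Theorem 1.4]{F22} for $p<8/3$, fails for $p\ge4$ on every half-strip.
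\end{remark}

\begin{theorem}[finite time blow-up in a periodic channel]\label{T3}
Let $p>4$ and $\varkappa\in\{0,1\}$. Let $u\in C([0,T];H^5)\cap C^1([0,T];L_2)$ solve
$$
u_t-\varkappa u_{xxxxx}+u_{xxx}+u_{xyy}+bu_x+g'(u)u_x=0\quad\text{on }(\R/\ell\mathbb Z)\times(0,L)
$$
with the conditions a) or c). Suppose that $\int_0^\ell u_0\,dx\equiv0$ and
$$
d\equiv\iint\bigl(2g^*(u_0)-\varkappa u_{0xx}^2-u_{0x}^2-u_{0y}^2\bigr)dxdy>0 .
$$
Then $T\le\ell L\|u_0\|\big/\sqrt{p(p-4)d}$.
\end{theorem}

\begin{remark}\label{R3}
For $g=u^7,u^9,\dots$, odd reflection in $y$ turns the case a) into the Cauchy problem on a two-dimensional torus, which is locally solvable for smooth data. Hence the ZK and KZK equations with these nonlinearities blow up in finite time on a torus, for instance from $u_0=A\sin(2\pi x/\ell)\sin(\pi y/L)$ with large $A$.

Some questions are not answered here. The solutions of Theorem \ref{T1} do not depend on $y$, and we do not prove that they are stable. We do not decide between the two alternatives in Theorem \ref{T2}. The range $8/3\le p<4$ for \eqref{1.2} is not covered.
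\end{remark}

The proof of Theorem \ref{T1} solves the equation backwards from the blow-up time, as in \cite{M90,BW,MP17,CM}, around an approximate solution of arbitrarily high order (compare \cite{KST}). The profile with a non-zero limit at $-\infty$, and the combination of the energy with a weighted mass, come from \cite{MMR}. As in \cite{LMR}, the rate is dictated by a term which breaks the scaling, here $u_{xxx}$. Three points are specific to our problem:
\begin{itemize}
\item nondegeneracy of $Q$ is obtained from a trace estimate;
\item a corrected scaling direction makes the linearized energy coercive and almost conserved, so no local virial estimate is needed;
\item the boundary conditions are produced by a penalization which keeps the Hamiltonian structure.
\end{itemize}
Theorems \ref{T2} and \ref{T3} use a virial identity in $y$ only. This idea goes back to \cite{TF,Sa} for the Kadomtsev--Petviashvili equation and to \cite{Gl,Kav} for the Schr\"odinger equation. The use of a truncated functional to obtain growth is in the spirit of \cite{DWZ}.

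Section \ref{S2} collects the properties of $Q$. The approximate solution is built in Section \ref{S3}, and Theorem \ref{T1} is proved in Section \ref{S4}. Section \ref{S5} contains the proofs of Theorems \ref{T2} and \ref{T3}. One explicit inequality is verified in Appendix \ref{A}.

\section{Preliminaries}\label{S2}

Let $\eta$ be a smooth non-decreasing function with $\eta=0$ on $(-\infty,0]$, $\eta>0$ on $(0,\infty)$ and $\eta=1$ on $[1,\infty)$. Profiles depend on a variable $z$. We put
$$
\theta(z)=\eta(-z),\quad \langle z\rangle=(1+z^2)^{1/2},\quad \Lambda=\tfrac12+z\partial_z,\quad \cL=\partial_z^4+1-9Q^8 .
$$

The existence of a real minimizer follows from concentration-compactness. Replacing $\widehat f$ by $|\widehat f|$ preserves $\|f\|$ and $\|f''\|$ and does not decrease $\|f\|_{L_{10}}$, because $10$ is an even integer (see \cite{BL}). So we may take $Q$ even with $\widehat Q\ge0$. The standard bootstrap in \eqref{1.5} gives $Q\in\cS$.

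The set $\Omega=\{\widehat Q>0\}$ is open and symmetric, and by \eqref{1.5} it equals the sum of nine copies of itself. Since $\Omega+\Omega$ is a neighborhood of zero, $\Omega=\R$. In particular $m\equiv\int Q>0$.

Multiplying \eqref{1.5} by $Q$ and by $\Lambda Q$ we find $\int Q^{10}=5\|Q''\|^2=\frac54\|Q\|^2$. Optimizing the quotient over dilations then gives
\begin{equation}\label{2.1}
\int f^{10}\le5\|Q\|^{-8}\|f\|^8\|f''\|^2,\qquad f\in H^2(\R).
\end{equation}
A direct computation shows that
\begin{equation}\label{2.2}
\cL Q'=0,\qquad \cL\Lambda Q=-4Q,\qquad \cL\Lambda f=(\Lambda+4)\cL f-4f+72Q^7(\Lambda Q)f .
\end{equation}

\begin{lemma}\label{L2.1}
The kernel of $\cL$ is spanned by $Q'$. There is $\delta_0\in(0,1)$ such that for all $f\in H^2(\R)$
\begin{equation}\label{2.3}
9\int Q^8f^2\le(1-\delta_0)\Bigl(\|f''\|^2+\int_{|z|<1/\delta_0}f^2\Bigr)+\frac1{\delta_0}\sum_{e\in\{Q,Q',\Lambda Q\}}(f,e)^2 .
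\end{equation}
\end{lemma}

\begin{proof}
The non-negative operator $(1+\partial_z^4)^{-1/2}\,9Q^8\,(1+\partial_z^4)^{-1/2}$ has trace
$$
\frac9{2\pi}\int\frac{d\xi}{1+\xi^4}\int Q^8=\frac9{2\sqrt2}\int Q^8<11
$$
by Lemma \ref{LA}. It has the eigenvalues $9$ and $1$, which correspond to $Q$ and $Q'$. All its other eigenvalues are therefore less than $1$. Hence $\ker\cL=\R Q'$, and $(\cL f,f)$ is positive definite on a subspace of codimension two.

If \eqref{2.3} is false, take a counterexample $f_n$ for $\delta_0=1/n$, normalized by $\|f_n''\|^2+\int_{-n}^nf_n^2=1$. Then $|f_n|\le c\langle z\rangle^{3/2}$, and a subsequence converges locally uniformly to some $f\in H^2$. This $f$ is orthogonal to $Q$, $Q'$, $\Lambda Q$ and satisfies $\|f''\|^2+\|f\|^2\le1\le9\int Q^8f^2$. By \eqref{2.2} and $(Q,\Lambda Q)=0$, the form of $\cL$ is non-positive on the three-dimensional span of $f$, $Q'$ and $\Lambda Q$. This is a contradiction.
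\end{proof}

Let $\mathcal P$ be the algebra of the functions $F=f+\theta F^\infty$, where $f\in\cS$ and $F^\infty$ is a polynomial. Define $\mathrm{pf}\!\int F=\int(F-\mathbf 1_{z<0}F^\infty)\,dz$. Then $\mathrm{pf}\!\int F'=-F^\infty(0)$.

\begin{lemma}\label{L2.2}
If $F\in\mathcal P$ and $(F,Q)=0$, then $(\cL H)'=F$ for some $H\in\mathcal P$ with $\deg H^\infty\le\deg F^\infty+1$ (where $\deg0=-1$).
\end{lemma}

\begin{proof}
The function $G=-\int_z^\infty F$ belongs to $\mathcal P$ and is orthogonal to $Q'$. Let $q$ be the polynomial with $q''''+q=G^\infty$. Then $G-\cL(\theta q)$ lies in $\cS$ and is orthogonal to $Q'$. By Lemma \ref{L2.1} it equals $\cL f$ for some $f\in H^4$, and the equation shows that $f\in\cS$. Take $H=f+\theta q$.
\end{proof}

Fix $P\in\mathcal P$ with $(\cL P)'=\Lambda Q$. Since $\int\Lambda Q=-m/2$, we have
\begin{equation}\label{2.4}
P^\infty=\frac m2,\qquad (P,Q)=-\frac14\int\cL P\,(\cL P)'=\frac{m^2}{32},\qquad \beta_1(P,Q)=\frac14\|Q'\|^2 .
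\end{equation}

\section{An approximate solution}\label{S3}

In this and the next section $g=u^9$, and the blow-up time is $t=0$. Equation \eqref{1.1} reads $u_t=\partial_xW(u)$, where $W(u)=u_{xxxx}-u_{xx}-bu-u^9$. Set
\begin{equation}\label{3.1}
z=\frac{x-X(t)}{\lambda(t)},\qquad \mu=\lambda^2,\qquad \lambda^4\lambda_t=-\beta(\mu),\qquad \lambda^4X_t=1 .
\end{equation}
For $u=\lambda^{-1/2}V(\mu,z)$ we have $u_t-\partial_xW(u)=\lambda^{-11/2}\mathcal R$, where
$$
\mathcal R=\mathcal T-\mathcal W',\qquad \mathcal T=\beta(\Lambda-2\mu\partial_\mu)V-V',\qquad \mathcal W=V''''-\mu V''-b\mu^2V-V^9 .
$$

\begin{lemma}\label{L3.1}
There are formal series $\beta=\sum_{j\ge1}\beta_j\mu^j$ and $V=Q+\sum_{j\ge1}\mu^jP_j$, with $P_j\in\mathcal P$ and $\deg P_j^\infty\le j-1$, for which $\mathcal R=0$. Here $\beta_1$ is the number from Theorem \ref{T1}, and
\begin{equation}\label{3.2}
(\cL P_1)'=\beta_1\Lambda Q+Q''',\qquad P_1^\infty=\beta_1P^\infty,\qquad (P_1,Q)=\tfrac12\|Q'\|^2 .
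\end{equation}
\end{lemma}

\begin{proof}
We argue by induction. The coefficient of $\mu^j$ in $\mathcal R$ is $\beta_j\Lambda Q-(\cL P_j)'+F_j$. Here $F_j\in\mathcal P$ depends only on $\beta_i,P_i$ with $i<j$, and $\deg F_j^\infty\le j-2$. If $(F_j,Q)=0$, we solve $(\cL P_j^0)'=F_j$ by Lemma \ref{L2.2}. Then $P_j=P_j^0+\beta_jP$ annihilates this coefficient for every value of $\beta_j$. The induction starts because $F_1=Q'''$. We must show that $\beta_j$ can be chosen so that $(F_{j+1},Q)=0$.

Let $e=\frac12(V''^2+\mu V'^2-b\mu^2V^2)-\frac1{10}V^{10}$. In the variables \eqref{3.1} the local energy identity is
\begin{gather*}
\mathcal W\mathcal R=\beta(4-2\mu\partial_\mu)e+\mathcal F',\\
\mathcal F=(\beta z-1)e-\tfrac12\mathcal W^2-V''\mathcal T'+(V'''-\mu V')\mathcal T .
\end{gather*}
Apply it to the series truncated at the order $j$, and write $\mathrm{pf}\!\int e=\sum\mathcal E_i\mu^i$. Since $\mathcal W=-Q+O(\mu)$ and $\mathcal R=\mu^{j+1}F_{j+1}+O(\mu^{j+2})$, the terms of order $j+1$ give
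\begin{equation}\label{3.3}
-(F_{j+1},Q)=\sum_{i=0}^j(4-2i)\beta_{j+1-i}\mathcal E_i-\mathcal F^\infty_{j+1}(0).
\end{equation}
We have $V^\infty=O(\mu)$, while $(V^\infty)'$, $\mathcal T^\infty$ and $\mathcal W^\infty$ are $O(\mu^2)$. Hence $\mathcal F^\infty=O(\mu^4)$, and $\mathcal F_{j+1}^\infty$ does not depend on $\beta_j$. Further, $\mathcal E_0=0$, and $\mathcal E_j+(Q,P_j)$ depends only on the preceding profiles.

For $j=1$ we have $\cL P_1^0=Q''$, so $P_1^0\in\cS$ and $(P_1^0,Q)=-\frac14(Q'',\Lambda Q)=\frac14\|Q'\|^2$. By \eqref{2.4} our value of $\beta_1$ gives \eqref{3.2} and
$$
\mathcal E_1=\tfrac12\|Q'\|^2-(P_1,Q)=0 .
$$
So \eqref{3.3} vanishes for $j=1$. It also vanishes for $j=2$, for any $\beta_2$, because the factor of $\mathcal E_2$ is zero. For $j\ge3$ the right-hand side of \eqref{3.3} is affine in $\beta_j$ with the non-zero slope $(2j-4)\beta_1(P,Q)$, and this determines $\beta_j$.
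\end{proof}

By Borel's lemma choose a smooth function $\beta(\mu)$ with this Taylor series. Since $dt/d\lambda=-\lambda^4/\beta$ and $dX/d\lambda=-1/\beta$, system \eqref{3.1} has a solution of the form
\begin{equation}\label{3.4}
t=-\lambda^3T_0(\mu),\qquad X=\lambda^{-1}X_0(\mu),\qquad T_0(0)=\frac1{3\beta_1},\quad X_0(0)=\frac1{\beta_1},
\end{equation}
with smooth $T_0$ and $X_0$. From now on $\lambda$ is small. A quantity is called \emph{flat} if it is $O(\lambda^N)$ for every $N$.

The series $V$ does not decay as $z\to-\infty$. We match it with a function which stays smooth up to $t=0$.

\begin{lemma}\label{L3.2}
There is a smooth function $w(t,x)$, $-1\le t\le0$, which vanishes for $x\le2$, has $\|w(0)\|$ as small as we please, and has the following properties:
\begin{enumerate}
\item $|\partial_t^k\partial_x^jw|\le c(j,k)\langle x\rangle^{-3/2-j-k}$;
\item all derivatives of $w_t-\partial_xW(w)$ are flat;
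\item for $X/2\le x\le X$ one has $\lambda^{1/2}w=\mu\widetilde A(\mu,\mu z)$, where $\widetilde A$ is smooth, and the Taylor series of this expression in $\mu$ is $V^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Seek $w=x^{-3/2}A(\sigma,\zeta)$ with $\sigma=t/x$ and $\zeta=x^{-2}$. Then
$$
w_t-\partial_xW(w)=x^{-5/2}\bigl(A_\sigma-\mathcal D(A)\bigr),
$$
where $\mathcal D(A)$ is a polynomial in $\zeta$ and in the functions $(\sigma\partial_\sigma)^i(\zeta\partial_\zeta)^jA$, and $\mathcal D(0)=0$. Let $A_0(\zeta)$ be smooth and vanish for $\zeta\ge\zeta_0$, where $\zeta_0\le1/4$. The equation $A_\sigma=\mathcal D(A)$ determines recursively a formal solution $\sum\sigma^kA_k(\zeta)$, with all $A_k$ vanishing for $\zeta\ge\zeta_0$. Borel's lemma gives a smooth $A$ with this expansion and the same support property. This proves (1) and (2).

By \eqref{3.4}, the representation in (3) holds with
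$$
\widetilde A(\mu,\nu)=(X_0+\nu)^{-3/2}A\Bigl(\frac{-\mu^2T_0}{X_0+\nu},\frac\mu{(X_0+\nu)^2}\Bigr).
$$
The Taylor series of $\mu\widetilde A(\mu,\mu z)$ is $\sum_{j\ge1}\mu^j\widetilde P_j(z)$ with polynomials $\widetilde P_j$. Let $a_i$ be the Taylor coefficients of $A_0$ at zero. Then $\widetilde P_j(0)$ equals $X_0(0)^{1/2-2j}a_{j-1}$ plus a function of $a_0,\dots,a_{j-2}$. So we can choose the $a_i$ such that $\widetilde P_j(0)=P_j^\infty(0)$ for all $j$.

Both $\sum\mu^j\widetilde P_j$ and $V^\infty$ are formal solutions of $\mathcal R=0$ with polynomial coefficients. At the order $j$ this equation prescribes $(\widetilde P_j''''+\widetilde P_j)'$, and so determines $\widetilde P_j$ up to a constant. Hence $\widetilde P_j=P_j^\infty$. Finally, cutting off $A_0$ closer to zero makes $\|w(0)\|=O(\zeta_0^{1/2})$ small.
\end{proof}

Again by Borel's lemma, let $\Phi(\mu,\cdot)$ be a smooth $\cS$-valued function with the Taylor series $Q+\sum\mu^j(P_j-\theta P_j^\infty)$. For a profile $f$ put $[f]=\eta(x-1)\lambda^{-1/2}f(z)$, and define
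$$
U=[\Phi]+\theta(z)w,\qquad R_U=U_t-\partial_xW(U).
$$
Both functions lie in $\cS(\R_x)$ for each $t<0$ and vanish for $x\le1$.

\begin{lemma}\label{L3.3}
Every $\partial_t^kR_U$ is flat in every seminorm of $\cS(\R_x)$. For all $j$ and $z$,
\begin{equation}\label{3.5}
|\partial_z^j(\lambda^{1/2}U-Q-\mu P_1)|\le c(j)\mu^2\langle z\rangle^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $z\ge1/\lambda$ the function $U$ is flat and rapidly decreasing. For $z\le-1/\lambda$ the difference $U-w$ is flat, and we use Lemma \ref{L3.2}(2). For $|z|\le1/\lambda$, Lemma \ref{L3.2}(3) shows that $\lambda^{1/2}U$ differs from the $N$-th partial sum of $V$ by $O(\mu^{N+1}\langle z\rangle^N)=O(\lambda^N)$. By Lemma \ref{L3.1} this partial sum gives $\mathcal R=O(\lambda^N)$ there. Each differentiation costs a fixed power of $\lambda$, and $N$ is arbitrary. This proves the first claim.

For $x\ge X/2$ inequality \eqref{3.5} is Taylor's formula. For $x\le X/2$ its left-hand side is bounded, while
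\begin{equation}\label{3.6}
\mu\langle z\rangle\ge c>0\qquad(x\le X/2). \qedhere
\end{equation}
\end{proof}

\section{Finite time blow-up}\label{S4}

Let $\omega(x)=\eta(-x)$. For $t_n\to-0$ and $\kappa=n$ we solve, backwards in time and on the whole line, the penalized problem
\begin{equation}\label{4.1}
u_t=\partial_x\bigl(W(u)+\kappa\omega u\bigr),\qquad u(t_n)=U(t_n).
\end{equation}
The classical energy method (as in \cite{Kato}) gives a smooth $\cS$-valued solution, which continues as long as its $H^2$-norm is bounded. It conserves $E(u)+\frac\kappa2\int\omega u^2dx$. Since $\omega U=0$, the difference $\eps=u-U$ satisfies
\begin{equation}\label{4.2}
\cA\eps=-\lambda^5(N_x+R_U),\qquad N=(U+\eps)^9-U^9-9U^8\eps,
\end{equation}
where
$$
\cA=\lambda^5(\partial_t-\partial_x\cH),\qquad \cH=\partial_x^4-\partial_x^2-b+\kappa\omega-9U^8 .
$$
A dot denotes $\lambda^5\frac d{dt}$. All constants below, including those hidden in $\lesssim$ and in the word ``flat'', are independent of $n$.

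Let $C_0=9\sup w^8$. Fix $K$ so large that
\begin{equation}\label{4.3}
\tfrac12\|f_x\|^2+K\int\bigl(\eta(x)+\omega(x)\bigr)f^2dx\ge(|b|+C_0+2)\|f\|^2,\qquad f\in H^1(\R).
\end{equation}
This is possible because $\eta+\omega$ is bounded from below outside every neighborhood of zero. Assume $\kappa\ge2K$. Put
$$
\chi=\frac{2x_+^6}{X^6+x^6},\qquad \varphi=K\eta(x)+\lambda^{-4}\chi ,
$$
$$
\cB(f,h)=\lambda^4\bigl((\cH+\varphi)f,h\bigr),\qquad
\|f\|_*^2=\lambda^4\Bigl(\|f\|_{H^2}^2+\kappa\int\omega f^2dx\Bigr)+\int\chi f^2dx .
$$
By \eqref{3.4} and \eqref{3.6},
\begin{equation}\label{4.4}
|\lambda^4\varphi-1|\lesssim\mu\langle z\rangle,\qquad \langle z\rangle^{-2}\lesssim\lambda^4+\chi .
\end{equation}
The symbol $\cO(\mu^k)$ stands for a function $h$ which vanishes for $x\le1$ and for which $\mu^{-k}\lambda^{1/2}h$, as a function of $z$, is bounded in $\cS$. By \eqref{4.4}, $\|\cO(1)\|_*\lesssim1$ and $|(\cO(1),f)|\lesssim\|f\|_*$.

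\begin{lemma}\label{L4.1}
One has $|\cB(f,h)|\lesssim\|f\|_*\|h\|_*$. If $(r,[Q'])=(r,[\Lambda Q])=0$, then
\begin{equation}\label{4.5}
\cB(r,r)\ge c\|r\|_*^2-C(r,[Q])^2,\qquad c>0 .
\end{equation}
For every smooth $\cS$-valued function $r(t)$,
\begin{equation}\label{4.6}
\lambda^5\frac d{dt}\cB(r,r)=2\cB(\cA r,r)+O(\mu\|r\|_*^2).
\end{equation}
\end{lemma}

\begin{proof}
Since $\lambda^{1/2}\theta|w|\lesssim\min(1,\mu\langle z\rangle)$, we have
$$
9\lambda^4U^8\le9Q^8(z)+C\mu\langle z\rangle^{-2}+C_0\lambda^4 .
$$
With \eqref{4.4} this gives the first claim. To obtain \eqref{4.5}, absorb $b$ and $C_0$ by \eqref{4.3} and apply \eqref{2.3} in the variable $z$. Here we use that $\chi\to1$ uniformly on $|z|<1/\delta_0$. The cut-off in $[e]$ changes the scalar products only by flat multiples of $\|r\|_*$.

The supports of $\varphi$ and $\omega$ do not overlap, and $(\cH r,\partial_x\cH r)=0$. Integration by parts therefore gives
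\begin{multline*}
\frac d{dt}\bigl((\cH+\varphi)r,r\bigr)-2\bigl((\cH+\varphi)r,\,r_t-\partial_x\cH r\bigr)
=\int\bigl(-5\varphi_xr_{xx}^2+(5\varphi_{xxx}-3\varphi_x)r_x^2\bigr)dx\\
+\int\bigl(\varphi_t-\partial_x^5\varphi+\varphi_{xxx}+b\varphi_x+9\varphi_xU^8-9(\partial_t+\varphi\partial_x)U^8\bigr)r^2dx .
\end{multline*}
Both $\lambda_t/\lambda$ and $X_t/X$ are $O(\lambda^{-3})$. Hence $|\varphi_t|\lesssim\lambda^{-7}\chi$, and $|\partial_x^j\varphi|\lesssim\lambda^{-3}$ for $1\le j\le5$. By \eqref{4.4},
$$
(\partial_t+\varphi\partial_x)z=\lambda^{-5}(\lambda^4\varphi-1+\beta z)=O(\lambda^{-3}\langle z\rangle).
$$
Also $|w_t|+\varphi|w_x|\lesssim\lambda^{-3/2}$. It follows that
$$
|U|+\lambda^3|(\partial_t+\varphi\partial_x)U|\lesssim1+\lambda^{-1/2}\langle z\rangle^{-1},
$$
and the eighth power of the right-hand side is $O(1+\lambda^{-4}\chi)$. So the two integrals above are $O(\lambda^{-7}\|r\|_*^2)$. Multiplying by $\lambda^9$ and differentiating the factor $\lambda^4$ we obtain \eqref{4.6}.
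\end{proof}

The two degenerate directions of $\cB$ are represented by
$$
Y=\lambda U_x,\qquad Z=[\Lambda Q+\mu Z_1],\qquad Z_1=(\Lambda-2)P_1+\tfrac32\beta_1P .
$$
The coefficient of $P$ is chosen so that $Z_1^\infty=0$, that is, $Z_1\in\cS$. We also put $\Psi=-\lambda^4W(U)$.

\begin{lemma}\label{L4.2}
With $\gamma=\frac38\|Q'\|^2>0$ and for every $r$,
\begin{gather}
\cA Y=-\beta Y+\lambda^6\partial_xR_U,\qquad \cA Z=4Y-\tfrac92\beta_1\mu Z+E_Z,\quad \|E_Z\|_*\lesssim\mu^{3/2},\label{4.7}\\
|\cB(Y,r)|+|\cB(Z,r)+4(r,[Q])|+|(\Psi-[Q],r)|\lesssim\mu\|r\|_*,\label{4.8}\\
(\Psi,Y)=0,\qquad (\Psi,Z)=\gamma\mu+O(\mu^2).\label{4.9}
\end{gather}
\end{lemma}

\begin{proof}
The formula for $\cA Y$ follows by differentiating the equation for $U$ in $x$. Next, $Y=[Q'+\mu P_1']+\cO(\mu^2)+\lambda\theta w_x$. Since $\|\theta w_x\|_{H^2}\lesssim1$ and $\int\chi x^{-5}dx\lesssim X^{-4}$, we have
\begin{equation}\label{4.10}
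\|Y-[Q'+\mu P_1']\|_*\lesssim\mu^{3/2}.
\end{equation}
By \eqref{3.5},
$$
\cA Z=\Bigl[-(\cL\Lambda Q)'+\mu\bigl(\beta_1\Lambda^2Q-(\cL Z_1)'+(\Lambda Q)'''+72(Q^7P_1\Lambda Q)'\bigr)\Bigr]+\cO(\mu^2).
$$
The last identity in \eqref{2.2} and the first in \eqref{3.2} give
$$
(\cL Z_1)'=\beta_1\Lambda^2Q+\tfrac92\beta_1\Lambda Q+(\Lambda Q)'''-4P_1'+72(Q^7P_1\Lambda Q)' .
$$
Thus $\cA Z=[4Q'+4\mu P_1'-\frac92\beta_1\mu\Lambda Q]+\cO(\mu^2)$, and \eqref{4.7} follows from \eqref{4.10}.

For $f\in\cS$, \eqref{3.5} and \eqref{4.4} give $\lambda^4(\cH+\varphi)[f]=[\cL f]+\cO(\mu)$. Together with \eqref{2.2}, \eqref{4.10} and the boundedness of $\cB$, this estimates the first two terms in \eqref{4.8}.

Every term of $W(U)-\theta W(w)$ contains $[\Phi]$, a derivative of $\theta$, or $\theta^9-\theta$, and so decays rapidly in $z$. Expanding in $\mu$ we find
$$
\Psi=[Q+\mu\Psi_1]+\cO(\mu^2)-\lambda^4\theta W(w),\qquad \Psi_1=Q''+P_1-\cL P_1\in\cS .
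$$
As $\|W(w)\|\lesssim1$ and $\lambda^4\|r\|\le\mu\|r\|_*$, this completes the proof of \eqref{4.8}. Clearly $(W(U),U_x)=0$. Finally, $(\Psi,Z)=\mu((Q,Z_1)+(\Psi_1,\Lambda Q))+O(\mu^2)$, and by \eqref{2.4} and \eqref{3.2}
\begin{equation*}
(Q,Z_1)+(\Psi_1,\Lambda Q)=2(P_1,Q)+\tfrac32\beta_1(P,Q)-\|Q'\|^2=\gamma . \qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{L4.3}
There is $t_0<0$ such that for large $n$ the solution of \eqref{4.1} exists on $[t_0,t_n]$, and $\|\eps\|_*$ is flat there.
\end{lemma}

\begin{proof}
Fix a large $M$ and suppose that $\|\eps\|_*\le\lambda^M$ on $[t,t_n]$. We shall improve this bound. Below, $c_0$ denotes exponents and $C$ denotes constants which do not depend on $M$. The constants in $O(\lambda^{2M-c_0})$ and $O(\lambda^{3M-c_0})$ may depend on $M$.

The matrix of the scalar products of $Y,Z$ with $[Q'],[\Lambda Q]$ tends to $\operatorname{diag}(\|Q'\|^2,\|\Lambda Q\|^2)$. So there is a unique decomposition
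$$
\eps=r+a_1Y+aZ,\qquad (r,[Q'])=(r,[\Lambda Q])=0,
$$
and $|a_1|+|a|+\|r\|_*\lesssim\|\eps\|_*$. Put $\cN^2=\|r\|_*^2+\mu a^2$. By \eqref{4.2} and \eqref{4.7},
\begin{equation}\label{4.11}
\cA r=-m_1Y-m_2Z-aE_Z+h,
\end{equation}
where
$$
m_1=\dot a_1-\beta a_1+4a,\qquad m_2=\dot a-\tfrac92\beta_1\mu a,\qquad h=-\lambda^5(N_x+R_U)-a_1\lambda^6\partial_xR_U .
$$

We claim that
\begin{equation}\label{4.12}
\|h\|=O(\lambda^{2M-c_0}),\qquad \cB(h,r)=O(\lambda^{3M-c_0}).
\end{equation}
Indeed, $R_U$ is flat, $N$ is at least quadratic in $\eps$, and $H^2\subset W^1_\infty$. Only two terms of $\cB(N_x,r)$ need comment. The first is $\int\frac{\partial N}{\partial\eps}\eps_{xxx}r_{xx}dx$. In it we substitute $r=\eps-a_1Y-aZ$ and integrate by parts once. The second is $\kappa\int\omega N_xr\,dx=9\kappa\int\omega\eps^9\eps_xdx$, which is at most $9\|\eps^7\eps_x\|_{L_\infty}\kappa\int\omega\eps^2dx$.

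Differentiating the orthogonality conditions gives $(\cA r,[e])=(r,\cO(1))$ for $e=Q'$ and $e=\Lambda Q$. So by \eqref{4.11}
\begin{equation}\label{4.13}
|m_1|+|m_2|\le C\cN+O(\lambda^{2M-c_0}).
\end{equation}

The derivative $\frac d{dt}E(U)=(W(U),R_U)$ is flat. Expanding the conserved energy of \eqref{4.1} around $U$, we therefore find $(\Psi,\eps)=O(\lambda^{2M-c_0})$. By \eqref{4.8} and \eqref{4.9} this means that
\begin{equation}\label{4.14}
(r,[Q])=-\gamma\mu a+O(\mu\cN)+O(\lambda^{2M-c_0}).
\end{equation}

Now define
$$
\mathcal G=\cB(r,r)+4\gamma\mu a^2 .
$$
Since $\gamma>0$, \eqref{4.5} and \eqref{4.14} give $\cN^2\le C\mathcal G+O(\lambda^{3M-c_0})$ for small $\lambda$. By \eqref{4.6}, \eqref{4.7}, \eqref{4.11} and \eqref{4.12},
$$
\dot{\mathcal G}=-2m_1\cB(Y,r)-2m_2\bigl(\cB(Z,r)-4\gamma\mu a\bigr)+O(\mu\cN^2)+O(\lambda^{3M-c_0}).
$$
By \eqref{4.8} and \eqref{4.14}, the factors of $m_1$ and $m_2$ are both $O(\mu\cN)+O(\lambda^{2M-c_0})$. Hence, by \eqref{4.13},
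$$
|\dot{\mathcal G}|\le C\mu\cN^2+O(\lambda^{3M-c_0}).
$$
As $\dot\lambda=-\beta\lambda$ and $\beta\sim\beta_1\mu$, we arrive at
$$
\lambda\frac{d\mathcal G}{d\lambda}\le C_1\mathcal G+O(\lambda^{3M-c_0}),\qquad \mathcal G\big|_{t=t_n}=0,
$$
where $C_1$ is independent of $M$.

If $3M-c_0>C_1$, integration yields $\cN^2=O(\lambda^{3M-c_0})$. The remaining parameter satisfies $\frac d{d\lambda}(\lambda a_1)=(4a-m_1)/\beta$ and vanishes at $t_n$. Altogether $\|\eps\|_*=O(\lambda^{3M/2-c_0})$. For $M>2c_0$ this is less than $\lambda^M/2$ as soon as $\lambda\le\lambda_M$. By continuity, $\|\eps\|_*\le\lambda^M$ on the whole interval where $\lambda(t_n)\le\lambda\le\lambda_M$.

One admissible value of $M$ defines $t_0$. All larger values then give flatness.
\end{proof}

\begin{lemma}\label{L4.4}
If $t_0$ is close enough to zero, then every $\partial_t^k\eps$ is flat on $[t_0,t_n]$ in every seminorm of $\cS(\overline\R_+)$.
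\end{lemma}

\begin{proof}
Let $\eps_k=\partial_t^k\eps$ and $M_k^2=\|\eps_k\|_{H^2}^2+\kappa\int\omega\eps_k^2dx$. We know that $M_0$ is flat. Suppose that $M_0,\dots,M_{k-1}$ are flat. Let $\cH_u$ be $\cH$ with $u$ in place of $U$. Then
$$
\partial_t\eps_k=\partial_x(\cH_u\eps_k-S_k)-\partial_t^kR_U,\qquad S_k=\partial_t^k(u^9-U^9)-9u^8\eps_k .
$$
Each term of $S_k$ contains some $\eps_j$ with $j<k$, and none contains $\eps_k$. So $S_k$ is flat in $H^2$, and $\partial_tS_k=q\eps_k+\text{flat}$ for some function $q$. As long as $M_1\le1$, which is a restriction only for $k=1$, we have
$$
|q|+u^8+|(u^8)_t|\lesssim1+\lambda^{-c_k}\mathbf 1_{x>0}
$$
with some exponent $c_k$. The equation for $\eps_{k-1}$ shows that $\eps_k$ is flat in $H^{-3}(\R_+)$. By interpolation between $H^{-3}$ and $H^2$, for every $\nu>0$,
$$
\lambda^{-c_k}\|\eps_k\|^2_{L_2(\R_+)}\le\nu M_k^2+\text{flat}.
$$

Put $I_k=(\cH_u\eps_k,\eps_k)-2(S_k,\eps_k)$. Since $9u^8\le1$ for $x<0$, the last inequality and \eqref{4.3} give $M_k^2\lesssim I_k+\text{flat}$. Moreover,
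$$
I_k'=-9\int(u^8)_t\eps_k^2dx-2(\partial_tS_k,\eps_k)-2(\cH_u\eps_k-S_k,\partial_t^kR_U),
$$
so $|I_k'|\lesssim M_k^2+\text{flat}$. The value $\eps_k(t_n)$ is determined by $U$ and $R_U$; it is flat and vanishes for $x\le1$. By Gronwall's lemma $M_k$ is flat. For $t_0$ close to zero this also closes the assumption $M_1\le1$.

On $\R_+$ the equation expresses $\partial_x^5\eps_k$ through $\eps_{k+1}$ and terms of lower order. Hence all $\eps_k$ are flat in every $H^j(\R_+)$.

Finally, let $J=\int_0^\infty x^j\eps^2dx$, $j\ge5$. Multiply the equation for $\eps$ by $x_+^j\eps$. The terms containing $U$ or $R_U$ are flat, so
$$
|J'|\lesssim\int_0^\infty\langle x\rangle^{j-1}(\eps^2+\eps_x^2+\eps_{xx}^2)\,dx+\text{flat}\lesssim J+\|\eps\|^2_{H^{2j}(\R_+)}+\text{flat}.
$$
Thus $J$ is flat. Interpolation and the equation give the remaining seminorms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
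By Lemma \ref{L4.4}, a subsequence of the solutions of \eqref{4.1} converges in $C^\infty([t_0,0);\cS(\overline\R_+))$ to a solution $u$ of \eqref{1.1}, and $u-U$ is flat. For fixed $t$ these solutions are bounded in $H^2(\R)$, and $\int\omega u^2dx=O(1/n)$ for them. So they tend to zero in $C^1[-1,0]$. Therefore $u=u_x=0$ at $x=0$.

The function $U-\lambda^{-1/2}Q(z)$ is bounded in $H^2(\R_+)$ and tends to $w(0)$ in $L_2$. The asymptotics follow from \eqref{3.4}. Since $\|u(t)\|^2\to\|Q\|^2+\|w(0)\|^2$, we obtain $\|u(t_0)\|<\|Q\|+\delta$ by taking first $\|w(0)\|$ and then $|t_0|$ small. It remains to shift the time.

In the cases b) and d), $u$ solves \eqref{1.2}--\eqref{1.4}. Let $\widetilde u\in L_\infty(0,T';\widetilde H^1_+)$ be another weak solution with the same initial value. Then $f=\widetilde u-u$ solves the linear problem with zero initial value and the right-hand side $-(\widetilde u^9-u^9)_x\in L_\infty(0,T';L_2)$. By \cite[Lemmas 2.5, 2.7 and Remark 2.2]{F22}, such a solution is unique in $L_2$, vanishes at $x=0$, and satisfies the $L_2$ energy inequality. Hence
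$$
\frac d{dt}\|f\|^2\le2(\widetilde u^9-u^9,f_x)=-2\bigl(u_x,\widetilde u^9-u^9-9u^8f\bigr)\le C\|f\|^2,
$$
because $u$, $u_x$ and $\widetilde u$ are bounded. So $f=0$. A strong solution on $[0,T]$ would thus coincide with $u$ and be bounded in $\widetilde H^1_+$, which is impossible.
\end{proof}

\begin{remark}\label{R4}
For the Cauchy problem no penalization is needed. Take $\omega\equiv0$, replace $K\eta(x)$ by the constant $K$, and in Lemma \ref{L4.4} work on $\R$ with even $j$. The rest of the proof is unchanged.
\end{remark}

\section{Solutions of negative energy}\label{S5}

Now let $W=u_{xxxx}-u_{xx}-u_{yy}-bu-g(u)$, so that \eqref{1.2} reads $u_t=W_x$. The operator
$$
D=(y-L)\partial_y+\tfrac12
$$
is antisymmetric on functions which vanish at $y=0$. For such functions $\|Du\|^2=\|(y-L)u_y\|^2-\frac14\|u\|^2\le L^2\|u_y\|^2$.

Let $J$ be a self-adjoint operator acting in $x$, with $0\le J\le I$. In the cases a) and c), integration by parts gives
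\begin{gather}
-(Ju_{yy},Du)=(Ju_y,u_y)-\frac L2\int (Ju_y)u_y\big|_{y=0}dx\le\|u_y\|^2,\label{5.1}\\
-(g(u),Du)=\iint\bigl(g^*(u)-\tfrac12ug(u)\bigr)dxdy=-\frac p2\iint g^*(u)\,dxdy .\label{5.2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{T3}]
Here the fourth derivative in $W$ carries the factor $\varkappa$. The quantities $\|u\|$ and $d$ are conserved, and $u$ keeps zero mean in $x$ for every $y$. Let $\partial_x^{-1}$ be the primitive of zero mean, and put $\mathcal V=(\partial_x^{-1}u,Du)$.

The operators $\partial_x^{-1}$ and $D$ commute and are antisymmetric, and $Du$ has zero mean in $x$. Hence
$$
\mathcal V'=2(\partial_x^{-1}u_t,Du)=2(W,Du).
$$
By antisymmetry of $D$, the terms $\varkappa u_{xxxx}-u_{xx}-bu$ do not contribute. By \eqref{5.1}, \eqref{5.2} and the inequality $2\iint g^*(u)\ge\|u_y\|^2+d$,
$$
\mathcal V'\le-\frac{p-4}2\|u_y\|^2-\frac p2d .
$$
On the other hand, $|\mathcal V|\le c_1\|u_y\|$ with $c_1=\ell L\|u_0\|/(2\pi)$. Therefore
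$$
\mathcal V'\le-\frac{p-4}{2c_1^2}\mathcal V^2-\frac p2d .
$$
A finite function cannot satisfy this Riccati inequality on an interval longer than $2\pi c_1/\sqrt{p(p-4)d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\mathcal K=1+\sup_{t\le T}\|u(t)\|_{\widetilde H^1_+}$. We write $C(\mathcal K)$ for any bound of the form $c(p,b,L)\mathcal K^{n(p)}$.

Since $u$ is bounded, $\psi^{1/2}g(u)_x\in L_2$. By \cite[Lemmas 2.5 and 2.8]{F22}, $u$ is the limit, in the norm of strong solutions, of smooth solutions of the linear problem whose right-hand sides tend to $-g(u)_x$. Along this approximation the traces $\tau_j=\partial_x^ju|_{x=0}$, $j=2,3,4$, converge in $L_2((0,T)\times(0,L))$. This justifies the computations below.

Multiplication of the equation by $u$ and by $W$ gives
\begin{equation}\label{5.3}
\frac d{dt}\|u\|^2=-\|\tau_2\|^2,\qquad \frac d{dt}E(u)=-\frac12\|\tau_4-\tau_2\|^2 .
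\end{equation}
In particular $2E(u)+b\|u\|^2\le-d$, and so
\begin{equation}\label{5.4}
2\iint g^*(u)\,dxdy\ge\|u_y\|^2+d .
\end{equation}
The localized energy inequality \cite[(3.17)]{F22} is derived without any restriction on the growth of $g$. With the weight $1+\frac2\pi\arctan x$ it bounds the integral of $u_{xxxx}^2$ over $(0,T)\times(0,1)\times(0,L)$ by $C(\mathcal K)T$. With \eqref{5.3} and the trace inequality we obtain
\begin{equation}\label{5.5}
\int_0^T\bigl(\|\tau_2\|^2+\|\tau_4\|^2\bigr)dt\le C(\mathcal K),\qquad \int_0^T\|\tau_3\|^2dt\le C(\mathcal K)T .
\end{equation}

On the half-line $\partial_x^{-1}$ is unbounded, so we truncate it. Extend functions by zero to $x<0$. For $R\ge1$ let $B$ and $A$ be the convolutions in $x$ with
$$
\tfrac12\operatorname{sgn}(x)e^{-|x|/R}\qquad\text{and}\qquad\tfrac1{2R}e^{-|x|/R},
$$
respectively. Then $B$ is antisymmetric, $\|B\|\le R$, $\partial_xB=I-A$ and $0\le A\le I$. Put
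$$
\mathcal V=(Bu,Du),\qquad \zeta(t,y)=\int_0^\infty e^{-x/R}Du\,dx .
$$
Since $W|_{x=0}=\tau_4-\tau_2$, for $x>0$ we have $Bu_t=(I-A)W-\frac12e^{-x/R}(\tau_4-\tau_2)$. Hence
$$
\tfrac12\mathcal V'=\bigl((I-A)W,Du\bigr)-\frac12\int_0^L(\tau_4-\tau_2)\zeta\,dy .
$$

The extension of $u$ by zero has two $x$-derivatives in $L_2$, and $D(I-A)$ is antisymmetric. So the terms $-u_{xx}-bu$ contribute nothing. Two integrations by parts show that $u_{xxxx}$ contributes $\frac12\int_0^L(R^{-1}\tau_3-R^{-2}\tau_2)\zeta\,dy$. For the other terms we use \eqref{5.1} with $J=I-A$, \eqref{5.2}, \eqref{5.4} and $p\ge4$. This gives
$$
\tfrac12\mathcal V'\le-d+\|Ag(u)\|\,\|Du\|+\bigl(\|\tau_2\|+\|\tau_4\|+R^{-1}\|\tau_3\|\bigr)\|\zeta\| .
$$

Here $|\mathcal V|\le C(\mathcal K)R$ and $\|\zeta\|\le C(\mathcal K)R^{1/2}$. By Young's inequality in $x$,
$$
\|Ag(u)\|\le\Bigl(\frac LR\Bigr)^{1/2}\sup_y\int|g(u)|\,dx\le2\Bigl(\frac LR\Bigr)^{1/2}\|u\|_{L_\infty}^{p-1}\|u\|\,\|u_y\| .
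$$
Integrating over $(0,T)$ and using \eqref{5.5}, we find
$$
d\,T\le C(\mathcal K)\bigl(R+TR^{-1/2}+T^{1/2}R^{1/2}\bigr).
$$
The choice $R=T^{1/2}$ gives $d\,T^{1/4}\le C(\mathcal K)$.
\end{proof}

\appendix
\section{}\label{A}

\begin{lemma}\label{LA}
$\int Q^8<3.42$. In particular, $\frac9{2\sqrt2}\int Q^8<10.9$.
\end{lemma}

\begin{proof}
Let $S=\int Q^{10}=\|Q''\|^2+\|Q\|^2=\frac54\|Q\|^2$. For $f=e^{-z^2/2}$ we have $\|f''\|^2=\frac34\sqrt\pi$, $\|f\|^8=\pi^2$ and $\int f^{10}=\sqrt{\pi/5}$. So \eqref{2.1} gives
$$
S^4\le\Bigl(\frac54\Bigr)^4\frac{15\sqrt5}4\pi^2<202.1 .
$$
For the unitary Fourier transform, Beckner's sharp Hausdorff--Young inequality \cite{Be} reads
$$
\int Q^8\le(2\pi)^{-3}\Bigl(\frac{(8/7)^7}8\Bigr)^{1/2}\|\widehat Q\|^8_{L_{8/7}}<0.002275\,\|\widehat Q\|^8_{L_{8/7}} .
$$
Put
$$
I_\sigma=\int(1+\xi^4)^{-\sigma}d\xi=\frac{\Gamma(\frac14)\Gamma(\sigma-\frac14)}{2\Gamma(\sigma)} .
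$$
Two applications of H\"older's inequality give
$$
\|\widehat Q\|_{L_{8/7}}^8\le S^4I_{4/3}^3,\qquad I_{4/3}^3\le I_{5/4}^2I_{3/2}=\frac{\Gamma(\frac14)^2}{\sqrt\pi}<7.417,
$$
where we used $\Gamma(\frac14)=3.62560\ldots$. It remains to note that $0.002275\cdot202.1\cdot7.417<3.42$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} W.~Beckner, \textit{Inequalities in Fourier analysis}, Ann. of Math. {\bf 102} (1975), 159--182.

\bibitem{BL} T.~Boulenger and E.~Lenzmann, \textit{Blowup for biharmonic NLS}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 50} (2017), 503--544.

\bibitem{BW} J.~Bourgain and W.~Wang, \textit{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa {\bf 25} (1997), 197--215.

\bibitem{BGMY} F.~Bozgan, T.-E.~Ghoul, N.~Masmoudi and K.~Yang, \textit{Blow-up dynamics for the $L^2$ critical case of the 2D Zakharov--Kuznetsov equation}, arXiv:2406.06568.

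\bibitem{CM} V.~Combet and Y.~Martel, \textit{Construction of multibubble solutions for the critical gKdV equation}, SIAM J. Math. Anal. {\bf 50} (2018), 3715--3790.

\bibitem{DWZ} D.~Du, Y.~Wu and K.~Zhang, \textit{On blow-up criterion for the nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. {\bf 36} (2016), 3639--3650.

\bibitem{F22} A.~V.~Faminskii, \textit{Initial-boundary value problems on a half-strip for the generalized Kawahara--Zakharov--Kuznetsov equation}, Z. Angew. Math. Phys. {\bf 73} (2022), art.~93. Numbering is that of arXiv:2202.11353.

\bibitem{FM} A.~V.~Faminskii and E.~V.~Martynov, \textit{On initial-boundary value problem on semiaxis for generalized Kawahara equation}, Sovrem. Mat. Fundam. Napravl. {\bf 65} (2019), 683--699.

\bibitem{FHRY} L.~G.~Farah, J.~Holmer, S.~Roudenko and K.~Yang, \textit{Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation}, arXiv:1810.05121.

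\bibitem{Gl} R.~T.~Glassey, \textit{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. {\bf 18} (1977), 1794--1797.

\bibitem{Kato} T.~Kato, \textit{On the Cauchy problem for the (generalized) Korteweg--de~Vries equation}, Adv. Math. Suppl. Stud. {\bf 8} (1983), 93--128.

\bibitem{Kav} O.~Kavian, \textit{A remark on the blowing-up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, Trans. Amer. Math. Soc. {\bf 299} (1987), 193--203.

\bibitem{Kaw} T.~Kawahara, \textit{Oscillatory solitary waves in dispersive media}, J. Phys. Soc. Japan {\bf 33} (1972), 260--264.

\bibitem{Koch} H.~Koch, \textit{Self-similar solutions to super-critical gKdV}, Nonlinearity {\bf 28} (2015), 545--575.

\bibitem{KSY} M.~O.~Korpusov, A.~G.~Sveshnikov and E.~V.~Yushkov, \textit{Blow-up of solutions of non-linear equations of Kadomtsev--Petviashvili and Zakharov--Kuznetsov types}, Izv. Ross. Akad. Nauk Ser. Mat. {\bf 78} (2014), no.~3, 79--110.

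\bibitem{KST} J.~Krieger, W.~Schlag and D.~Tataru, \textit{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. {\bf 171} (2008), 543--615.

\bibitem{Lan} Y.~Lan, \textit{Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations}, Comm. Math. Phys. {\bf 345} (2016), 223--269.

\bibitem{LY} Y.~Lan and X.~Yuan, \textit{Construction of blow-up solution with minimal mass for 2D cubic Zakharov--Kuznetsov equation}, arXiv:2508.16960.

\bibitem{L14} N.~A.~Larkin, \textit{The 2D Kawahara equation on a half-strip}, Appl. Math. Optim. {\bf 70} (2014), 443--468.

\bibitem{LMR} S.~Le~Coz, Y.~Martel and P.~Rapha\"el, \textit{Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. {\bf 32} (2016), 795--833.

\bibitem{MM} Y.~Martel and F.~Merle, \textit{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. {\bf 15} (2002), 617--664.

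\bibitem{MMR} Y.~Martel, F.~Merle and P.~Rapha\"el, \textit{Blow up for the critical generalized Korteweg--de~Vries equation. I: Dynamics near the soliton}, Acta Math. {\bf 212} (2014), 59--140.

\bibitem{MP17} Y.~Martel and D.~Pilod, \textit{Construction of a minimal mass blow up solution of the modified Benjamin--Ono equation}, Math. Ann. {\bf 369} (2017), 153--245.

\bibitem{MP26} Y.~Martel and D.~Pilod, \textit{Continuum of finite point blowup rates for the critical generalized Korteweg--de~Vries equation}, arXiv:2601.20801.

\bibitem{M90} F.~Merle, \textit{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{M01} F.~Merle, \textit{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. {\bf 14} (2001), 555--578.

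\bibitem{Sa} J.-C.~Saut, \textit{Remarks on the generalized Kadomtsev--Petviashvili equations}, Indiana Univ. Math. J. {\bf 42} (1993), 1011--1026.

\bibitem{TF} S.~K.~Turitsyn and G.~E.~Fal'kovich, \textit{Stability of magnetoelastic solitons and self-focusing of sound in antiferromagnets}, Soviet Phys. JETP {\bf 62} (1985), 146--152.

\bibitem{ZK} V.~E.~Zakharov and E.~A.~Kuznetsov, \textit{On three-dimensional solitons}, Soviet Phys. JETP {\bf 39} (1974), 285--288.

\end{thebibliography}
\end{document}
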